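\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\mathrm e}
\renewcommand{\i}{\mathrm i}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\vB}{\mathcal B}
\newcommand{\vE}{\mathcal E}
\newcommand{\vF}{\mathcal F}
\newcommand{\vH}{\mathcal H}
\newcommand{\vL}{\mathcal L}
\newcommand{\vM}{\mathcal M}
\newcommand{\vQ}{\mathcal Q}
\newcommand{\vR}{\mathcal R}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{remark}[thm]{Remark}
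\numberwithin{equation}{section}

\title[Surfaces of finite total curvature]{Rellich theorem and limiting
absorption on surfaces of finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Laplacian of a complete noncompact surface with
integrable Gauss curvature has no eigenvalues whenever the Cohn-Vossen
inequality is strict. No pointwise bound, sign or symmetry is imposed
on the curvature. If every end has quadratic area growth we also prove
Besov space bounds of the resolvent at positive energies, so that the
spectrum is purely absolutely continuous, and we identify the boundary
values of the resolvent by Sommerfeld radiation conditions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Laplacian $H=-\Delta_g$ on $\vH=L^2(M)$ for a
Riemannian surface $(M,g)$ subject to the condition below. We write $K$
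for the Gauss curvature, $\d A$ for the area element and $r$ for the
distance to a fixed point.

\begin{cond}\label{cond}
The surface $M$ is connected, oriented, noncompact and without boundary.
The metric $g$ is smooth and complete, and
\[
\int_M|K|\,\d A<\infty .
\]
\end{cond}

By completeness $H$ is essentially self-adjoint on $C_c^\infty(M)$. By
Huber's theorem \cite{Hu1}, outside a compact set $M$ is a finite union
of ends $E$, each conformal to a half-cylinder $[0,\infty)\times S^1$
with coordinates $(t,\theta)$. The total geodesic curvature of the
circle $\{t\}\times S^1$ has a limit $2\pi a_E$ as $t\to\infty$, which
we call the \emph{angle} of $E$. The Gauss--Bonnet formula gives
\begin{equation}\label{eq:CV}
2\pi\chi(M)-\int_MK\,\d A=2\pi\sum_Ea_E .
\end{equation}
The angles are non-negative, and the area of $E\cap\{r<R\}$ is
$\pi a_ER^2+o(R^2)$, see \cite{SST}. So the left side of \eqref{eq:CV}
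is non-negative (the Cohn-Vossen inequality), and positive angle means
quadratic area growth.

The problem of extending the theorems of Rellich \cite{Re} and Kato
\cite{Ka} on absence of positive eigenvalues to complete manifolds has a
long history. Yau \cite{Ya} asked whether non-negative sectional
curvature suffices, and Hua and Qin \cite{HQ} recently found a
counterexample in dimension three. Decay of the curvature to zero does
not suffice either \cite{Do1}. For positive results we refer to
\cite{Es,EF,DG,Do2,Ku1,IS1,Li}, and for the limiting absorption
principle and radiation conditions to \cite{Ku2,IS2}. These works assume
rotational symmetry, or pointwise bounds on the radial curvature or on
the Hessian of an exhaustion function. For potentials on $\R^d$ integral
conditions are known to suffice \cite{IJ,KT}, but the metric
perturbations allowed in \cite{KT} again obey pointwise derivative
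bounds. We show that on a surface the scale invariant integral condition
above is enough. It allows, for instance, infinitely many sharply
smoothed cone points of both signs placed anywhere, provided that their
angle defects are summable. To our knowledge the results are new even
when $K$ has a fixed sign.

In a planar conformal coordinate on $E$ the equation $Hu=\lambda u$
becomes a zero energy Schr\"odinger equation with a negative potential
$V$, roughly of size $|x|^{2a_E-2}$. Slowly decaying negative potentials
were treated at zero energy in \cite{FS,Sk,IT} under pointwise bounds
and a virial condition. Here $x\cdot\nabla V/V$ may be unbounded above
and below in every neighbourhood of infinity. As in the Besov space bound
of \cite{Sk}, we shall measure a solution after multiplying it by the
square root of the local momentum.

\subsection{Results}
Condition \ref{cond} is in force in all statements.

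\subsubsection{Absence of eigenvalues}

\begin{thm}[Rellich theorem]\label{thm:rellich}
Let $E$ be an end of positive angle and let $\lambda>0$. Suppose that
$-\Delta_gu=\lambda u$ in $E$ and that
\begin{equation}\label{eq:liminf}
\liminf_{R\to\infty}R^{-1}\int_{E\cap\{r<R\}}|u|^2\,\d A=0 .
\end{equation}
Then $u=0$ in $E$.
\end{thm}

\begin{corollary}\label{cor}
If $\int_MK\,\d A<2\pi\chi(M)$, then $H$ has no eigenvalues and
$\sigma(H)=[0,\infty)$.
\end{corollary}

The power of $R$ in \eqref{eq:liminf} is optimal already in the flat
plane. The strict inequality in Corollary \ref{cor} cannot be omitted. To
see this take $g=\d t^2+\rho(t)^2\d\theta^2$ on $\R\times S^1$ with
$\rho(t)=1$ for $|t|\ge1$ and $\rho(0)>1$. On functions
$u(t)\e^{\i m\theta}$ the essential spectrum begins at $m^2$, and for
large $m$ a trial function supported near $t=0$ produces an eigenvalue
below $m^2$.

\subsubsection{Resolvent bounds}
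Put $\Omega_0=\{r<1\}$ and $\Omega_n=\{2^{n-1}\le r<2^n\}$ for $n\ge1$.
The Besov spaces $\vB$ and $\vB^*$ of Agmon and H\"ormander \cite{AH}
are defined by the norms
\[
\|f\|_{\vB}=\sum_n2^{n/2}\|f\|_{L^2(\Omega_n)},\qquad
\|u\|_{\vB^*}=\sup_n2^{-n/2}\|u\|_{L^2(\Omega_n)} .
\]
The closed subspace $\vB_0^*\subset\vB^*$ consists of the $u$ with
$2^{-n/2}\|u\|_{L^2(\Omega_n)}\to0$. Let $R(z)=(H-z)^{-1}$.

\begin{thm}[Besov space bound]\label{thm:besov}
Suppose that all ends have positive angle. For every compact interval
$I\subset(0,\infty)$ there is a constant $C$ such that
\begin{equation}\label{eq:besov}
\|R(z)f\|_{\vB^*}\le C\|f\|_{\vB}\quad
\text{for }\Re z\in I,\ \Im z\ne0,\ f\in\vB .
\end{equation}
The spectrum of $H$ is purely absolutely continuous.
\end{thm}

The theorem covers every complete plane with integrable curvature and
$\int K\,\d A<2\pi$, in particular every Cartan--Hadamard surface of
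finite total curvature.

\subsubsection{Sommerfeld radiation condition}
Let $\mathbf n$ be a smooth vector field on $M$ which on each end is the
outward unit normal of the circles $\{t\}\times S^1$.

\begin{thm}[Outgoing and incoming solutions]\label{thm:somm}
Suppose that all ends have positive angle, and let $\lambda>0$ and
$f\in\vB$. Then $R(z)f$ has a weak-star limit $R(\lambda\pm\i0)f$ in
$\vB^*$ as $z\to\lambda$ with $\pm\Im z>0$. This limit is the only
solution $u\in\vB^*$ of $(-\Delta_g-\lambda)u=f$ for which
\begin{equation}\label{eq:somm}
(\mathbf n\mp\i\sqrt\lambda)u\in\vB_0^* .
\end{equation}
\end{thm}

The proofs rest on a local estimate, Proposition \ref{prop:local}. In
conformal coordinates the curvature exerts a force with kernel of size
$|x-y|^{-1}$, and taking absolute values in a Morawetz identity loses a
logarithm of the frequency. We avoid the loss by writing the error as a
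superposition of momentum fluxes across rays, and by estimating these
fluxes together with a Morrey norm. In Section \ref{sec:end} this yields
a Morawetz bound on an end with summable errors. In Section
\ref{sec:rellich} we combine that bound with a version of Kato's
monotonicity argument, based at radii selected by a maximal function of
the curvature. Theorems \ref{thm:besov} and \ref{thm:somm} are proved in
Section \ref{sec:resolvent}.

\section{Local estimates}\label{sec:local}

In this section we work in the Euclidean plane. Discs are denoted by
$B(y,\rho)$, and $\D=B(0,1)$. Let $k\ge1$ and $\eta\in[-1,1]$. Let $\mu$
be a real measure with bounded density, carried by $B(0,2)$ and of total
variation at most $\epsilon\le10^{-4}$. Let $h\in C^1(\R^2)$ be real
with $|h|+|\nabla h|\le C_0$. We put
\begin{equation}\label{eq:Phi}
\psi(x)=-\frac1{2\pi}\int\log|x-y|\,\d\mu(y),\qquad
\Phi=\log k+\psi+h .
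\end{equation}
Constants $C$ depend only on $C_0$.

Fix $v\in C_c^\infty(\D)$ and let $q=\Delta v+(1+\i\eta)\e^{2\Phi}v$.
We introduce
\begin{equation}\label{eq:dens}
\begin{aligned}
\vE&=\e^{-\Phi}|\nabla v|^2+\e^{\Phi}|v|^2,&
W&=\e^{-\Phi}\big(\Re\nabla v\otimes\nabla\bar v-\tfrac12\vL I\big),\\
\vL&=|\nabla v|^2-\e^{2\Phi}|v|^2,&
Y&=\e^{-\Phi}\Re\big((q-\i\eta\e^{2\Phi}v)\nabla\bar v\big),
\end{aligned}
\end{equation}
and the cofactor matrix $\widetilde W=(\operatorname{tr}W)I-W$. Then
$|W|\le C\vE$ and $\operatorname{tr}W=\e^\Phi|v|^2$, and differentiation
gives
\begin{equation}\label{eq:id}
\div W=\widetilde W\nabla\Phi+Y,\qquad
\vL=\div\Re(\bar v\nabla v)-\Re(q\bar v).
\end{equation}
The number of wavelengths across $B(y,\rho)$ is measured by
\[
N(y,\rho)=k\rho\,\e^{\psi_\rho(y)},\qquad
\psi_\rho(y)=-\frac1{2\pi}\int\log\max(\rho,|y-y'|)\,\d\mu(y').
\]
For a unit vector $\omega$ let $\omega^\perp$ be its rotation by
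$\pi/2$. We shall compare the finite quantities
\begin{align*}
\vM&=\sup_{y,\rho}\ \rho^{-1}\max\big(1,N(y,\rho)^{-1/2}\big)
\int_{B(y,\rho)}\vE\,\d x,\\
\vF&=\sup_{y,\omega}\Big|\int_0^\infty W(y+s\omega)\omega^\perp\,\d s\Big|,\\
\vQ&=k^{-1}\!\int\e^{-2|\psi|}\big(|\nabla v|^2+k^2|v|^2+|q|^2\big)\d x
+|\eta|\!\int\big(|\nabla v|^2+\e^{2\Phi}|v|^2\big)\d x .
\end{align*}

\begin{proposition}\label{prop:local}
There exist $\epsilon_0,C>0$, depending only on $C_0$, such that
$\vM+\vF\le C\vQ$ whenever $\epsilon\le\epsilon_0$.
\end{proposition}

Three lemmas precede the proof.

\subsection{Weights and error terms}
Directly from the definition, for $\rho'\le\rho$,
\begin{equation}\label{eq:N}
(\rho/\rho')^{1-\epsilon}\le N(y,\rho)/N(y,\rho')\le(\rho/\rho')^{1+\epsilon}.
\end{equation}
Also $N(y',\rho)\asymp N(y,\rho)$ if $|y-y'|\le2\rho$, and
\begin{equation}\label{eq:psirho}
|\psi_\rho(y)|\le\epsilon(|\log\rho|+\log4)\quad\text{for }|y|\le2 .
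\end{equation}
For $|y|\le2$ the equation $N(y,\ell)=1$ therefore has a unique solution
$\ell=\ell(y)$, and $\ell\le2$.

\begin{lemma}\label{lem:weights}
Let $B=B(y,\rho)$, $N=N(y,\rho)$ and $w=\e^{100|\psi-\psi_\rho(y)|}$.
Then
\begin{gather}
\int_Bw\,\d x\le C\rho^2,\qquad
\int_Bw\,\vE\,\d x\le C\rho\min(1,N^{1/2})\vM,\label{eq:w1}\\
\int_B|x-y|^{-1}\e^{-\Phi}\vE\,\d x\le C\rho N^{-1/2}\vM.\label{eq:w2}
\end{gather}
\end{lemma}

\begin{proof}
For $x\in B$ we have
$|\psi(x)-\psi_\rho(y)|\le C+\frac1{2\pi}\int\log^+(\rho/|x-y'|)\,\d|\mu|(y')$.
Jensen's inequality, used as in \cite{BM}, gives a probability measure
$\nu$ with
\[
w(x)\le C\int\max(1,\rho/|x-y'|)^{1/100}\,\d\nu(y').
\]
This implies the first bound. For the second we decompose dyadically
around each $y'\in B(y,2\rho)$ and use $N(y',\rho')\le CN$ for
$\rho'\le\rho$. Finally, on $B(y,\rho')$,
\begin{equation}\label{eq:wave}
\e^{-\Phi}\le C\rho'N(y,\rho')^{-1}\e^{|\psi-\psi_{\rho'}(y)|}.
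\end{equation}
So by \eqref{eq:w1} the shell $\rho'/2\le|x-y|<\rho'$ contributes at
most $C\rho'N(y,\rho')^{-1/2}\vM$ to \eqref{eq:w2}. We sum over dyadic
$\rho'\le\rho$ using \eqref{eq:N}.
\end{proof}

By \eqref{eq:psirho} and \eqref{eq:w1},
\begin{equation}\label{eq:w3}
\int_{B(y,\rho)}\e^{p|\psi|}\vE\,\d x\le C\rho^{1-p\epsilon}\vM
\quad\text{for }|y|\le2,\ \rho\le6,\ 0\le p\le100 .
\end{equation}
The densities $\vE$ and $k^{-1}|\nabla v|^2+k|v|^2$ are comparable up to
a factor $C\e^{|\psi|}$. Hence \eqref{eq:w3} and the Cauchy--Schwarz
inequality give
\begin{equation}\label{eq:source}
\int(\vE+|Y|)\,\d x\le C\big((\vQ\vM)^{1/2}+\vQ\big).
\end{equation}

For $L\ge1$ let $\vM_L$ be the supremum of
$\rho^{-1}\int_{B(y,\rho)}\vE\,\d x$ over the discs with
$N(y,\rho)\ge L$. Clearly $\vM_L\le\vM$.

\begin{lemma}\label{lem:lagr}
Suppose $|y|\le2$, $\rho\le2$ and $N(y,\rho)\ge L\ge1$. Let $b$ be a
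Lipschitz function with $|b|\le\max(\rho,|x-y|)^{-1}$ and
$|\nabla b|\le\max(\rho,|x-y|)^{-2}$. Then
\[
\Big|\int b\,\e^{-\Phi}\vL\,\d x\Big|\le
C\big(L^{-1}(\vM_L\vM)^{1/2}+\epsilon\vM+(\vQ\vM)^{1/2}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:id} and $2|v||\nabla v|\le\vE$, the left side is at most
\[
\int\big(|\nabla b|+|b||\nabla\Phi|\big)\e^{-\Phi}\vE\,\d x
+\int|b|\e^{-\Phi}|q||v|\,\d x .
\]
Put $\rho_n=2^n\rho$, $B_n=B(y,\rho_n)$ and $N_n=N(y,\rho_n)\ge2^{n/2}L$.
Only those $n$ with $\rho_n\le6$ are needed to cover $\D$. On $B_0$, and
on $B_n\setminus B_{n-1}$ for $n\ge1$, we have $|b|\le C\rho_n^{-1}$ and
$|\nabla b|+|b||\nabla h|\le C\rho_n^{-2}$. By \eqref{eq:w1} and
\eqref{eq:wave},
\[
\rho_n^{-2}\int_{B_n}\e^{-\Phi}\vE
\le\rho_n^{-2}\Big(\int_{B_n}\vE\Big)^{1/2}
\Big(\int_{B_n}\e^{-2\Phi}\vE\Big)^{1/2}
\le CN_n^{-1}(\vM_L\vM)^{1/2}.
\]
Next we use $|\nabla\psi(x)|\le\int|x-y'|^{-1}\d|\mu|(y')$. For
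$y'\in B(y,2\rho_n)$ we apply \eqref{eq:w2} on $B(y',3\rho_n)$. For the
other $y'$ we have $|x-y'|\ge|x-y|$ on $B_n$, and we apply \eqref{eq:w2}
on $B_n$. The result is
\[
\rho_n^{-1}\int_{B_n}|\nabla\psi|\e^{-\Phi}\vE\le C\epsilon N_n^{-1/2}\vM .
\]
Finally, by \eqref{eq:psirho}, \eqref{eq:w1} and \eqref{eq:wave},
\begin{align*}
\rho_n^{-1}\int_{B_n}\e^{-\Phi}|q||v|
&\le C\vQ^{1/2}\Big(\rho_n^{-2}\int_{B_n}\e^{3|\psi|-2\Phi}\vE\Big)^{1/2}\\
&\le C\vQ^{1/2}\big(N_n^{-2}\rho_n^{1-3\epsilon}\vM\big)^{1/2}.
\end{align*}
Summation in $n$ completes the proof.
\end{proof}

For a vector field $X$ let $\|X\|_*$ be the supremum of $|X|$ plus the
supremum, over all straight lines, of the total variation of $X$ along
the line. Put
\[
\vR=\epsilon\vF+(\vQ\vM)^{1/2}+\vQ .
\]

\begin{lemma}\label{lem:null}
For every Borel vector field $X$ with $\|X\|_*<\infty$,
\begin{equation}\label{eq:null}
\Big|\int X\cdot\widetilde W\nabla\psi\,\d x\Big|\le\epsilon\|X\|_*\vF,
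\qquad
\Big|\int X\cdot\div W\,\d x\Big|\le C\|X\|_*\vR .
\end{equation}
\end{lemma}

\begin{proof}
In polar coordinates around $y$, with $\omega=(\cos\theta,\sin\theta)$,
\[
\int X\cdot\widetilde W\frac{x-y}{|x-y|^2}\,\d x
=\int_0^{2\pi}\!\!\int_0^\infty(X\cdot\widetilde W\omega)(y+s\omega)\,\d s\,\d\theta .
\]
The vector $\widetilde W\omega$ is the rotation of $W\omega^\perp$ by
$-\pi/2$. Hence its integral over $(s,\infty)$ has length at most $\vF$
for every $s$. Integration by parts in $s$ bounds the inner integral by
$\|X\|_*\vF$, and integration against $\d|\mu|(y)/2\pi$ gives the first
inequality. The second follows from the first, \eqref{eq:id} and
\eqref{eq:source}.
\end{proof}

\subsection{Morrey space and flux bounds}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $L\ge1$ be a parameter. The constants below do not depend on it.

\step{I} We estimate $\vM_L$ with the multiplier of Perthame and Vega
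\cite{PV}. Discs with $\rho>1$ contribute at most $C\vR$ by
\eqref{eq:source}. So let $\rho\le1$, $|y|\le2$ and $N(y,\rho)\ge L$. Put
$b=\max(\rho,|x-y|)^{-1}$ and $X=b\,(x-y)$. Then $\|X\|_*\le C$, and with
$\omega=(x-y)/|x-y|$,
\[
W:\nabla X+\tfrac12b\,\e^{-\Phi}\vL=
\begin{cases}\vE/(2\rho)&\text{in }B(y,\rho),\\
b\,\e^{-\Phi}|\omega^\perp\cdot\nabla v|^2&\text{outside }B(y,\rho).
\end{cases}
\]
We integrate and apply Lemmas \ref{lem:lagr} and \ref{lem:null}. After
taking the supremum and absorbing $\vM_L^{1/2}$ we get
\begin{equation}\label{eq:ML}
\vM_L\le C(\vR+\epsilon\vM+L^{-2}\vM).
\end{equation}

\step{II} We show that
\begin{equation}\label{eq:M}
\vM\le CL^{3/2}\vM_L+C\vQ .
\end{equation}
Consider a disc $B(y,\rho)$ meeting $\D$, and let $N=N(y,\rho)$. If
$N\ge1/4$, then by \eqref{eq:N} we reach a disc admissible for $\vM_L$
by multiplying the radius by at most $CL^{3/2}$. Such discs obey the
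bound \eqref{eq:M}.

If $N<1/4$, then $\rho<1$, $|y|\le2$ and $\rho\le\ell/2$, where
$\ell=\ell(y)$. Put $J=\ell^{-1}\int_{B(y,\ell)}\vE\,\d x+\vQ$. By the
case already treated, $J\le CL^{3/2}\vM_L+\vQ$. Rescale $B(y,\ell)$ to
$\D$. This replaces $\Phi$ by $\Phi'=\psi-\psi_\ell(y)+h$ and $q$ by
$q'=\ell^2q$, and $\|\e^{|\Phi'|}\|_{L^{100}(\D)}\le C$ by
\eqref{eq:w1}. H\"older's inequality gives
$\|v\|^2_{W^{1,3/2}(\D)}\le CJ$, and, since
$k=\ell^{-1}\e^{-\psi_\ell(y)}$,
\[
\|q'\|_{L^{7/4}(\D)}^2\le C\ell^2\e^{2|\psi_\ell(y)|}k\vQ
\le C\ell^{1-3\epsilon}\vQ\le CJ .
\]
Using $W^{1,3/2}\subset L^6$ and the equation we find
$\|\Delta v\|^2_{L^{7/4}(\D)}\le CJ$. By interior regularity and the
embedding $W^{2,7/4}\subset W^{1,14}$, the squared $W^{1,14}$ norm of $v$
on $B(0,1/2)$ is at most $CJ$. One more use of H\"older's inequality
gives, in the original variables,
\[
\rho^{-1}\int_{B(y,\rho)}\vE\,\d x\le C(\rho/\ell)^{3/5}J\le CN^{1/2}J .
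\]
This proves \eqref{eq:M}.

\step{III} We show that
\begin{equation}\label{eq:F}
\vF\le C(\vR+\vM).
\end{equation}
It suffices to consider rays issuing from a point $y$ with $|y|\le1$. Let
$P(\theta)=\int_0^\infty W(y+s\omega)\omega^\perp\,\d s$, where
$\omega=(\cos\theta,\sin\theta)$. The difference of two values of $P$ is
the integral of $\div W$ over a convex sector. So it is $O(\vR)$ by
\eqref{eq:null}. For any $\theta_0$ and any unit vector $\xi$ it follows
that
\begin{align*}
\pi\,\xi\cdot P(\theta_0)+O(\vR)
&=\int_0^{2\pi}(1+\xi\cdot\omega^\perp)\,\omega^\perp\cdot P(\theta)\,\d\theta\\
&=\int\frac{1+\xi\cdot\omega^\perp}{|x-y|}\;\omega^\perp\cdot W\omega^\perp\,\d x .
\end{align*}
We split the last integral by a smooth cutoff at $|x-y|\asymp\ell(y)$.
The inner part is $O(\vM)$, by the factor $N^{-1/2}$ in the definition of
$\vM$ and \eqref{eq:N}. In the outer part we use
$1+\xi\cdot\omega^\perp\ge0$ and
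$\omega^\perp\cdot W\omega^\perp\ge-\frac12\e^{-\Phi}\vL$. By Lemma
\ref{lem:lagr} with $L=1$ this part is at least $-C(\vM+\vQ)$. Thus
$\xi\cdot P(\theta_0)\ge-C(\vR+\vM)$ for every $\xi$, and \eqref{eq:F}
follows.

For small $\epsilon$, \eqref{eq:F} gives $\vF\le C(\vM+\vQ)$. Inserting
this in \eqref{eq:ML} and \eqref{eq:M} we obtain
\[
\vM\le CL^{3/2}\big(\epsilon\vM+(\vQ\vM)^{1/2}+\vQ\big)+CL^{-1/2}\vM .
\]
We choose first $L$ large and then $\epsilon_0$ small.
\end{proof}

\section{Estimates on an end}\label{sec:end}

\subsection{Conformal coordinates}
We use the following form of Huber's theorem \cite{Hu1,Hu2}, see also
\cite{HT}. Under Condition \ref{cond} each end $E$ has a conformal
coordinate $w$, $0<|w|\le1$, in which $g=\e^{2\tilde\phi}|\d w|^2$ and
\[
\tilde\phi(w)=-\frac1{2\pi}\int\log|w-w'|\,\d\mu(w')+\beta\log|w|+\tilde h(w).
\]
Here $\mu$ is the restriction of $K\,\d A$ to $E$, $\beta\in\R$, and
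$\tilde h$ is harmonic in the whole disc $|w|<1$.

Put $w=\e^{-t-\i\theta}$ and $a=-\beta-1$. Points of the cylinder are
written $x=(t,\theta)$ and $y=(s,\theta')$. From now on $\nabla$,
$\Delta$, $\d x$, $|x-y|$ and discs refer to the flat cylinder, whereas
the norms of $L^2(\cdot)$ and $H^1(\cdot)$ on subsets of $M$ refer to
$g$. Since
\[
|w-w'|^2=(\e^{-2t}+\e^{-2s})\Big(1-\frac{\cos(\theta-\theta')}{\cosh(t-s)}\Big),
\]
we have $g=\e^{2\phi}(\d t^2+\d\theta^2)$ with $\phi=\phi_0(t)+\Psi(x)$,
where
\begin{gather*}
\phi_0(t)=at+\tilde h(0)-\frac1{4\pi}\int\log(\e^{-2t}+\e^{-2s})\,\d\mu(y),\\
\Psi=G*\mu+\tilde h-\tilde h(0),\qquad
G(t,\theta)=-\frac1{4\pi}\log\Big(1-\frac{\cos\theta}{\cosh t}\Big).
\end{gather*}
Note that $\phi_0'\to a$ and that $\phi_0''$ is bounded. The function
$G(x)+\frac1{2\pi}\log|x|$ is smooth near $0$, and away from $0$ both $G$
and $\nabla G$ are $O(\e^{-|t|})$. The total geodesic curvature
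$\int\partial_t\phi\,\d\theta$ tends to $2\pi a$, so $a=a_E$. We assume
$a>0$.

Let $\bar\mu$ be the image of $|\mu|$ under $y\mapsto s$, and put
\[
\epsilon(t)=\e^{-t}+\int\e^{-|t-s|}\,\d\bar\mu(s),\qquad
A_j=\{j\le t\le j+1\}.
\]
Given $\lambda>0$ let $\Phi=\phi+\frac12\log\lambda$,
$k(t)=\sqrt\lambda\,\e^{\phi_0(t)}$ and $k_j=k(j)$. In what follows $t$
and $j$ are large, and all thresholds and constants are uniform for
$\lambda$ in a compact subset of $(0,\infty)$. We have
$k_{j+1}/k_j\to\e^a$. The numbers $\alpha_j=\epsilon(j)+k_j^{-1/2}$ are
summable, and $\alpha_{j+1}\asymp\alpha_j$.

Since $|\Psi|\le C\epsilon(t)+\frac1{2\pi}\int\log^+(1/|t-s|)\,\d\bar\mu(s)$,
Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\int_j^{j+1}\max_\theta\e^{2|\Psi|}\,\d t\le C .
\end{equation}
So the segments $\theta=\mathrm{const}$ in $A_j$ have length at most
$Ck_j$, every curve crossing $A_j$ has length at least $ck_j$, and $A_j$
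has area $\asymp k_j^2$. In particular
\begin{equation}\label{eq:r}
r\asymp k_j\quad\text{on }A_j .
\end{equation}

To apply Section \ref{sec:local} on a disc $B(x_0,d)$ with $d\le1$, we
rescale it to $\D$. This replaces $\Phi$ by $\Phi+\log d$. On $\D$ the
latter has the form \eqref{eq:Phi}, with $k=k(t_0)d$, with $\mu$
restricted to $B(x_0,2d)$, and with
\begin{equation}\label{eq:h}
|\nabla h|\le C,\qquad |h|\le C+C\bar\mu([t_0-3,t_0+3])\log(1/d).
\end{equation}
These bounds follow from the properties of $G$. They hold on $B(0,3/2)$,
so we may extend $h$ from $\D$ using a cutoff. For $d=1$ we also have
\begin{equation}\label{eq:Psipsi}
|\Psi-\psi|+|\nabla(\Psi-\psi)|\le C\epsilon(t_0)\quad\text{on }B(x_0,1).
\end{equation}

\subsection{A Morawetz bound}
Let $z=\lambda(1+\i\eta)$ with $|\eta|\le1$, and let $u$ be smooth with
$(-\Delta_g-z)u=f$ on $E$. Equivalently,
\[
\Delta u+(1+\i\eta)\e^{2\Phi}u=q,\qquad q=-\e^{2\phi}f .
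\]
We define $\vE,\vL,W,Y$ by \eqref{eq:dens} with $u$ in place of $v$, and
we put
\begin{gather*}
F_j=k_j^{-1}\int_{A_j}\e^{-2|\Psi|}\big(|\nabla u|^2+k_j^2|u|^2\big)\d x,\qquad
S_j=k_j\|f\|^2_{L^2(A_j)},\\
D_j=|\eta|\,\|u\|_{H^1(A_j)}^2,\qquad Q_j=\sum_{|i-j|\le2}(F_i+S_i+D_i),\\
Z_j=\alpha_jQ_j+(S_{j-1}+S_j)^{1/2}Q_j^{1/2}+D_{j-1}+D_j .
\end{gather*}
Let $e_t$ be the coordinate vector in the $t$ direction.

\begin{lemma}\label{lem:strip}
Let $b=b(t)$ be supported in $[j-1,j+1]$ with $|b|+|b'|\le1$. Then
\begin{gather}
\int_{|t-j|\le1}\e^{5|\Psi|}\vE\,\d x\le CQ_j,\label{eq:s1}\\
\Big|\int b\,e_t\cdot\widetilde W\nabla\Psi\,\d x\Big|
+\Big|\int b\,\e^{-\Phi}\vL\,\d x\Big|\le C\alpha_jQ_j,\label{eq:s2}\\
\int_{|t-j|\le1}|Y|\,\d x\le CZ_j.\label{eq:s3}
\end{gather}
\end{lemma}

\begin{proof}
Cover the strip $|t-j|\le1$ by a fixed number of discs $B(x_0,1/2)$
centred in it. For each of them take $v=\chi u$, where
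$\chi\in C_c^\infty(B(x_0,1))$ equals $1$ on $B(x_0,1/2)$. Then
$\vQ\le CQ_j$. For the term of $\vQ$ containing $\eta$ we use here that
\[
\int_{A_i}|u|^2\d x\le C\int_{A_i}|\nabla u|^2\d x+C\Big(\int_{A_i}|u|\,\d x\Big)^2
\le C\|u\|^2_{H^1(A_i)},
\]
by the Poincar\'e inequality and \eqref{eq:jensen}. Proposition
\ref{prop:local} gives $\vM+\vF\le CQ_j$, and \eqref{eq:s1} follows from
\eqref{eq:w3}. In particular
\begin{equation}\label{eq:s4}
\int_{|t-j|\le1}\big(|\nabla u|^2+k^2|u|^2\big)\d x+\|u\|^2_{L^2(A_j)}\le Ck_jQ_j .
\end{equation}

For the first term in \eqref{eq:s2} we insert a partition of unity
subordinate to the covering, and we use \eqref{eq:null},
\eqref{eq:Psipsi} and \eqref{eq:s1}. By \eqref{eq:id} the second term is
at most
\[
C\int_{|t-j|\le1}\big((1+|\nabla\Psi|)\e^{-\Phi}\vE+\e^{\phi}|f||u|\big)\d x .
\]
The first part is at most $Ck_j^{-1/2}Q_j$, by \eqref{eq:w2} on the discs
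$B(y,3)$, $y\in B(x_0,2)$. The second is at most $Ck_j^{-1}Q_j$ by
\eqref{eq:s4}. Finally \eqref{eq:s3} follows from \eqref{eq:s4} and
$|Y|\le C\e^\phi|f||\nabla u|+|\eta|\e^\Phi|u||\nabla u|$.
\end{proof}

For $m=m(t)$ smooth and of compact support, integration of
$\div(mWe_t)$ gives, by \eqref{eq:id},
\begin{equation}\label{eq:mor}
\int\big(m'W_{tt}+m\phi_0'W_{\theta\theta}\big)\d x
=-\int m\,e_t\cdot\big(\widetilde W\nabla\Psi+Y\big)\d x .
\end{equation}
Here $W_{tt}=\e^{-\Phi}(|u_t|^2-\vL/2)$ and
$W_{\theta\theta}=\e^{-\Phi}(|u_\theta|^2-\vL/2)$. Fix a smooth function
$m_0$ with $m_0=0$ on $(-\infty,-1]$, $m_0=1$ on $[2,\infty)$ and
$m_0'>0$ on $(-1,2)$. Put $m_j=m_0(\cdot-j)$.

\begin{proposition}\label{prop:mor}
For large $j$ and all $n\ge j+3$,
\begin{equation}\label{eq:morbound}
F_j+\int_{j\le t\le n-1}\e^{-\Phi}|u_\theta|^2\,\d x\le C\sum_{i=j-1}^nZ_i+CQ_n .
\end{equation}
\end{proposition}

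\begin{proof}
Use \eqref{eq:mor} with $m$ equal to $m_j$ times a cutoff which decreases
from $1$ to $0$ on $[n-1,n]$. By a partition of unity in $t$ and Lemma
\ref{lem:strip}, the right side of \eqref{eq:mor} and the terms
containing $\vL$ are bounded by $C\sum_{i=j-1}^nZ_i$. The remaining term
with the derivative of the cutoff is bounded by $CQ_n$. Since
$\phi_0'\ge a/2$, the right side of \eqref{eq:morbound} therefore
controls
\[
\int_{t\le n-1}\e^{-\Phi}\big(m_j'|u_t|^2+m_j|u_\theta|^2\big)\d x .
\]
In particular it controls the integral of $\e^{-\Phi}|\nabla u|^2$ over
$j-\frac12\le t\le j+\frac32$. Since
$\vE=2\e^{-\Phi}|\nabla u|^2-\e^{-\Phi}\vL$, by \eqref{eq:s2} it also
controls $\int_{A_j}\vE\,\d x\ge cF_j$.
\end{proof}

\section{Rellich theorem}\label{sec:rellich}

The monotone quantity below is a variant of Kato's \cite{Ka}. We choose
the exponential weight by solving a Riccati equation, a device from
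semiclassical resolvent estimates \cite{Da,DH,Sh}.

\begin{proof}[Proof of Theorem \ref{thm:rellich}]
We use the notation of Section \ref{sec:end} with $f=0$ and $\eta=0$.

\step{I} We show that $F_j$ decays faster than any exponential. We have
$F_j\le Ck_j^{-1}\|u\|^2_{H^1(A_j)}$. So \eqref{eq:liminf}, \eqref{eq:r}
and Caccioppoli's inequality on $M$ give $\liminf_nQ_n=0$. Proposition
\ref{prop:mor} implies
\[
\max_{J\le j\le n+2}F_j\le
C\Big(\sum_{i\ge J-3}\alpha_i\Big)\max_{J-3\le j\le n+2}F_j+CQ_n .
\]
For large $J$ we absorb the terms with $j\ge J$ on the right, and we let
$n\to\infty$ along a sequence on which $Q_n\to0$. This gives
$\sup_{j\ge J}F_j\le o(1)\max_{J-3\le j<J}F_j$ as $J\to\infty$. By
iteration, for every $A>0$ and all sufficiently large $J$,
\begin{equation}\label{eq:decay}
F_j\le C_A\e^{-A(j-J)}\max_{J\le i\le J+2}F_i\quad\text{for }j\ge J .
\end{equation}

\step{II} We smooth the coefficient $\e^{2\Phi}$ on a very small scale.
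Let $l(t)=\e^{-(4a+6)t}$ and
\begin{gather*}
\Psi_2(x)=\frac1{2\pi}\int\log^+\frac{l(s)}{|x-y|}\,\d\mu(y),\qquad
\Psi_1=\Psi-\Psi_2,\\
V_1=k^2\e^{2\Psi_1},\qquad V_2=\e^{2\Phi}-V_1 .
\end{gather*}
Then $\Psi_1$ is locally Lipschitz, and
\begin{gather}
|\Psi_1|\le C\epsilon(t)+Ct\,\bar\mu([t-1,t+1]),\qquad
|\nabla\Psi_1|\le C\epsilon(t)+C\zeta,\label{eq:Psi1}\\
\zeta(x):=\int_{|x-y|\le1}\frac{\d|\mu|(y)}{l(t)+|x-y|}
\le\bar\zeta(t):=\int_{|t-s|\le1}\frac{\d\bar\mu(s)}{l(t)+|t-s|}.\notag
\end{gather}
In particular $\log V_1=2at+o(t)$. By Jensen's inequality
$\e^{2|\Psi_2|}-1$ is bounded by an average over $\theta'$ of the
functions $\max(1,Cl(t)/|\theta-\theta'|)^{1/4}-1$. These have norm at
most $Cl(t)^{1/2}$ in $L^2(S^1)$. Hence for large $t$
\begin{equation}\label{eq:V2}
\|V_2(t,\cdot)\|_{L^2(S^1)}\le C\e^{-2t},\qquad
\partial_tV_1\ge(\tfrac32a-C_1\zeta)V_1 .
\end{equation}
Test the equation with $\chi^2\bar u$, where $\chi$ is a real cutoff
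supported far out. By \eqref{eq:V2} and $H^1(S^1)\subset L^\infty(S^1)$
the term with $V_2$ can be absorbed, and we get
\begin{equation}\label{eq:cacc}
\int|\nabla(\chi u)|^2\d x\le C\int\big(V_1\chi^2+|\nabla\chi|^2\big)|u|^2\d x .
\end{equation}
Fix any $t_*$ so large that these estimates hold for $t\ge t_*$, and that
$\frac34a\le\phi_0'\le2a$ there. We shall prove that $u(t_*,\cdot)=0$.

\step{III} Let $\delta\in(0,1)$, to be fixed small. The constants below
are independent of $\delta$ and of the number $T$ which we now select.
There exist arbitrarily large $T$ such that
\begin{equation}\label{eq:good}
\int_{|s-T|\le d}s\,\d\bar\mu(s)\le\delta d\quad\text{for all }d>0 .
\end{equation}
Indeed $\int_0^Rs\,\d\bar\mu=o(R)$, because $\bar\mu$ is finite. So for
large $R$ and $T\in[R,2R]$ the inequality holds when $d\ge R$. By the
weak type bound for the Hardy--Littlewood maximal function, the set of
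$T\in[R,2R]$ for which it fails for some $d<R$ has measure $o(R)$.

Fix such a $T$ and put $\kappa=k(T)$. From \eqref{eq:good} and
\eqref{eq:Psi1} we get, for $t\ge t_*$,
\begin{equation}\label{eq:good1}
t\,\bar\mu([t-3,t+3])\le C\delta(1+|t-T|),\qquad|\Psi_1|\le C+C\delta|t-T| .
\end{equation}
Summing over $O(T)$ dyadic shells, each contributing $O(\delta/T)$, we
also get
\begin{equation}\label{eq:good2}
\int_{|s-T|\le8}\frac{\d\bar\mu(s)}{l(T)+|s-T|}\le C\delta .
\end{equation}
Furthermore
\begin{equation}\label{eq:good3}
\int_{T-d}^T\bar\zeta\,\d t\le C\delta d\quad\text{for }0<d\le T-t_* .
\end{equation}
In fact, for fixed $s$ the kernel defining $\bar\zeta$ has integral at
most $Cs$ in $t$, so \eqref{eq:good} handles the part $|s-T|\le2d$. The
other part occurs only for $d<1$, and it is covered by \eqref{eq:good2}.

\step{IV} We construct the monotone quantity. Let $p\ge0$ be a Lipschitz
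function on $[t_*,\infty)$ with $p=0$ on $[T,\infty)$ and
$p\le C\kappa^2$. It will be specified below. Solve
\[
\tau'=\tau^2-1-p,\qquad\tau=1\text{ on }[T,\infty),
\]
in the direction of decreasing $t$. By comparison with constants the
solution exists on $[t_*,\infty)$, and $1\le\tau\le C\kappa$. The function
$v=\exp(\int_T^t\tau)\,u$ satisfies
\[
v_{tt}+v_{\theta\theta}+(V_1+1+p)v=2\tau v_t-V_2v .
\]
With $\|\cdot\|$ denoting the norm of $L^2(S^1)$, put
\[
\Theta(t)=\|v_t\|^2-\|v_\theta\|^2+\int(V_1+1+p)|v|^2\,\d\theta .
\]
Then
\[
\Theta'=4\tau\|v_t\|^2-2\Re\int V_2v\bar v_t\,\d\theta
+\int(\partial_tV_1+p')|v|^2\,\d\theta .
\]
By \eqref{eq:V2}, and since $t_*$ is large, the middle term is bounded in
absolute value by
\[
\e^{-t}\big(\|v_t\|^2+\|v\|^2+\|v_\theta\|^2\big)
=\e^{-t}\Big(2\|v_t\|^2+\int(2+V_1+p)|v|^2\d\theta-\Theta\Big),
\]
and $\e^{-t}(2+V_1)\le\frac a2V_1$. With $\varrho=\exp(\e^{-t})\in[1,2]$
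we conclude that
\begin{equation}\label{eq:Theta}
(\varrho\Theta)'\ge\int\big(\varrho V_1(a-C_1\zeta)+(\varrho p)'\big)|v|^2\,\d\theta .
\end{equation}

For small $\delta$, \eqref{eq:good1} provides constants $c_2,C_2>0$ such
that $2C_1V_1\le C_2\kappa^2\e^{-a(T-t)}$ for $t_*\le t\le T$, and
$c_2\kappa^2\le\frac a2V_1$ for $T-1\le t\le T$. For $t\le T$ we now
define $p$ by
\[
\varrho(t)p(t)=\kappa^2\int_t^T
\big(c_2\mathbf 1_{[T-1,T]}(s)-C_2\bar\zeta(s)\e^{-a(T-s)}\big)\d s .
\]
By \eqref{eq:good3} the integral of the negative term is at most
$C\delta\min(1,T-t)$. So for small $\delta$
\begin{equation}\label{eq:p}
\tfrac14c_2\kappa^2\min(1,T-t)\le p(t)\le c_2\kappa^2 ,
\end{equation}
and $p$ has the required properties. With this choice the coefficient of
$|v|^2$ in \eqref{eq:Theta} is at least $\frac a2V_1$ for $t<T$. By
\eqref{eq:decay} and \eqref{eq:s4} the function $\Theta$ is integrable at
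infinity, so it tends to zero along a sequence. Integration of
\eqref{eq:Theta} yields
\begin{equation}\label{eq:Theta2}
(\varrho\Theta)(t_*)\le-\frac a2\int_{t>t_*}V_1|v|^2\d x
+2C_1\int_{t>T}\zeta V_1|v|^2\d x .
\end{equation}

\step{V} We estimate the last integral. For $x_0=(t_0,\theta_0)$ with
$t_0\ge T$ put
\begin{gather*}
d=d(x_0)=\min\big(1,\max(\kappa^{-1},(t_0-T)/4)\big),\\
U(x_0)=\int_{B(x_0,d)}\big(|\nabla u|^2+k^2|u|^2\big)\d x .
\end{gather*}
We claim that for small $\delta$
\begin{equation}\label{eq:claim}
\int_{B(x_0,d/2)}\zeta k^2|u|^2\,\d x\le C\delta\,\e^{t_0-T}U(x_0).
\end{equation}

Rescale $B(x_0,d)$ to $\D$. We have $k(t_0)d\ge1$. If $d<1$, then
$t_0\le T+4$ and $\log(1/d)\le CT$. So by \eqref{eq:good1} the function
$h$ in \eqref{eq:h} is bounded uniformly in all cases. Apply Proposition
\ref{prop:local} to $u$ times a cutoff equal to $1$ on $B(x_0,d/2)$, with
$\epsilon=\bar\mu([t_0-3,t_0+3])$. Here $\vQ\le CU(x_0)/(k(t_0)d)$.
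Together with \eqref{eq:w3} this gives
\[
\int_{B(y,\rho)\cap B(x_0,d/2)}k^2|u|^2\d x\le C(\rho/d)^{1-\epsilon}U(x_0)
\quad\text{for }y\in B(x_0,2d),\ \rho\le4d .
\]
For $\rho\ge l(t_0)$ we have $(\rho/d)^{-\epsilon}\le C\e^{C\delta(t_0-T)}$
by \eqref{eq:good1}. Summing over $O(t_0)$ dyadic values of $\rho$ we
obtain, for $y\in B(x_0,2d)$,
\[
\int_{B(x_0,d/2)}\frac{k^2|u|^2}{l(t)+|x-y|}\,\d x
\le C\frac{t_0}d\,\e^{C\delta(t_0-T)}U(x_0).
\]
By \eqref{eq:good} we have $t_0|\mu|(B(x_0,2d))\le C\delta d(1+t_0-T)$.
Hence these points $y$ contribute as claimed in \eqref{eq:claim}. Points
$y\notin B(x_0,2d)$ enter $\zeta$ on $B(x_0,d/2)$ only if $d<1$. For them
$|x-y|\ge c(d+|s-T|)$, so by \eqref{eq:good2} they add at most $C\delta$
to $\zeta$. This proves \eqref{eq:claim}.

The function $d$ is Lipschitz with constant $1/4$. We can therefore cover
$\{t\ge T\}$ by discs $B(x_i,d_i/2)$, where $t_i\ge T$ and $d_i=d(x_i)$,
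such that the discs $B(x_i,2d_i)$ have bounded overlap. The latter discs
lie in $\{t\ge T-2/\kappa\}$. For $t\ge T$ and small $\delta$ we have
$V_1|v|^2\le C\e^{3(t-T)}k^2|u|^2$, and so
\[
\int_{t>T}\zeta V_1|v|^2\d x\le C\delta\sum_i\e^{4(t_i-T)}U(x_i).
\]
Let $U_0$ be the integral of $\kappa^2|u|^2$ over $T-2/\kappa<t<T+10$. By
\eqref{eq:cacc} the terms with $t_i\le T+8$ have sum at most $CU_0$. For
the other terms we use \eqref{eq:s4}, and then \eqref{eq:decay} with
$J=\lfloor T\rfloor+3$ and $A=2a+5$. Their sum is at most
$C\kappa\max_{J\le i\le J+2}F_i$, which again is at most $CU_0$ by
\eqref{eq:cacc}. In the region defining $U_0$ we have $V_1\ge c\kappa^2$,
and $|v|\ge c|u|$ because $\tau\le C\kappa$. Consequently
\[
\int_{t>T}\zeta V_1|v|^2\d x\le C\delta\int_{t>t_*}V_1|v|^2\d x .
\]

\step{VI} Fix $\delta$ so small that the right side of \eqref{eq:Theta2}
is non-positive. Then $\Theta(t_*)\le0$, and by \eqref{eq:p}
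\[
\tfrac14c_2k(T)^2\|u(t_*,\cdot)\|^2\le\|u_\theta(t_*,\cdot)\|^2 .
\]
Letting $T\to\infty$ through values satisfying \eqref{eq:good} we get
$u(t_*,\cdot)=0$. As $t_*$ was any large number, $u$ vanishes near
infinity. By unique continuation \cite{Ar} it vanishes in $E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{eq:CV} some end has positive angle. Theorem \ref{thm:rellich}
and unique continuation exclude positive eigenvalues. An eigenfunction
with eigenvalue zero would be constant, and $M$ has infinite area.

Suppose that some $\lambda>0$ is not in $\sigma(H)$. Choose a small
coordinate disc $O$, a non-zero solution $w$ of $-\Delta_gw=\lambda w$ in
$O$, and $f\in C_c^\infty(O)$ with $\int fw\,\d A\ne0$. By Theorem
\ref{thm:rellich} and unique continuation, $u=R(\lambda)f$ vanishes
outside a compact disc in $O$. Green's formula then gives
$\int fw\,\d A=0$, a contradiction.
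\end{proof}

\section{Resolvent bounds and Sommerfeld radiation condition}
\label{sec:resolvent}

In this section all ends have positive angle. By \eqref{eq:r} each $A_j$
meets a bounded number of the sets $\Omega_n$, and conversely.

\begin{proof}[Proof of Theorem \ref{thm:besov}]
Since $\vB\subset\vH\subset\vB^*$, we may assume $z=\lambda(1+\i\eta)$
with $0<|\eta|\le1$. By density we may take $f\in C_c^\infty(M)$. Let
$u=R(z)f$ and $\Gamma=\|u\|_{\vB^*}+\|f\|_{\vB}$. The real and imaginary
parts of $\langle u,(H-z)u\rangle=\langle u,f\rangle$ give
$|\eta|\|u\|^2_{H^1(M)}\le C\|f\|_{\vB}\Gamma$. Thus on each end
\[
\sum_jD_j\le C\|f\|_{\vB}\Gamma,\qquad\sum_jS_j^{1/2}\le C\|f\|_{\vB}.
\]
Caccioppoli's inequality gives $F_j\le C\Gamma^2$, so $Q_j\le C\Gamma^2$.
Also $Q_n\to0$, since $u\in H^1(M)$. We let $n\to\infty$ in Proposition
\ref{prop:mor} and then use \eqref{eq:s4}. With
$\gamma_j=\sum_{i\ge j-3}\alpha_i$, which tends to zero, we obtain
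\begin{equation}\label{eq:tail}
k_j^{-1}\|u\|^2_{L^2(A_j)}+\int_{t\ge j}\e^{-\Phi}|u_\theta|^2\d x
\le C\gamma_j\Gamma^2+C\|f\|_{\vB}\Gamma .
\end{equation}

Suppose that \eqref{eq:besov} fails. Then there are $z_n$ and
$u_n=R(z_n)f_n$ with $\|u_n\|_{\vB^*}=1$ and $\|f_n\|_{\vB}\to0$.
Necessarily $\Im z_n\to0$. After passing to a subsequence,
$z_n\to\lambda\in I$ and $u_n\to u$ in $L^2_{\rm loc}$, where
$-\Delta_gu=\lambda u$. By \eqref{eq:tail} the supremum defining
$\|u_n\|_{\vB^*}$ is attained in a fixed compact set for large $n$, so
$u\ne0$. But \eqref{eq:tail} also shows that $u\in\vB_0^*$, and then
$u=0$ by Theorem \ref{thm:rellich} and unique continuation. This proves
\eqref{eq:besov}.

It follows that the spectrum in $(0,\infty)$ is purely absolutely
continuous, see \cite[Section XIII.6]{RS}. Zero is not an eigenvalue by
Corollary \ref{cor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:somm}]
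The two cases are related by complex conjugation, and we treat the upper
sign. Note that \eqref{eq:somm} means that on each end
\begin{equation}\label{eq:somm2}
k_j^{-1}\int_{A_j}|u_t-\i\e^\Phi u|^2\,\d x\to0 .
\end{equation}

\step{I} We prove uniqueness. Let $u\in\vB^*$ satisfy
$-\Delta_gu=\lambda u$ and \eqref{eq:somm}. Then $Q_j$ is bounded, by
Caccioppoli's inequality. On each end the flux
$\int\Im(\bar uu_t)\,\d\theta$ is independent of $t$, and by Green's
formula the fluxes of the ends have sum zero. By \eqref{eq:somm2} and
\eqref{eq:s4} the flux equals $\lim_j\int_{A_j}\e^\Phi|u|^2\d x$. So each
flux is non-negative, and hence each is zero. By \eqref{eq:s1},
\[
k_j^{-1}\|u\|^2_{L^2(A_j)}\le C\Big(\int_{A_j}\e^\Phi|u|^2\d x\Big)^{1/2}
\Big(\int_{A_j}\e^{2|\Psi|}\vE\,\d x\Big)^{1/2}\to0 .
\]
Thus $u\in\vB_0^*$, and $u=0$ by Theorem \ref{thm:rellich} and unique
continuation.

\step{II} Let $f\in C_c^\infty(M)$ and $u=R(z)f$ with $0<\eta\le1$. Take
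$j$ so large that $f=0$ on the support of $m=m_j$. The identities below
are justified by cutting off at $t=n$, since $Q_n\to0$. We use
\eqref{eq:mor}, drop the non-negative term
$m\phi_0'\e^{-\Phi}|u_\theta|^2$, and apply \eqref{eq:s2} and
\eqref{eq:besov}. Since $e_t\cdot Y=-\eta\e^\Phi\Im(\bar uu_t)$ on the
support of $m$, this gives
\begin{align*}
\int m'W_{tt}\,\d x
&\le C\gamma_j\|f\|_{\vB}^2+\eta\int m\,\e^\Phi\Im(\bar uu_t)\,\d x\\
&\le C\gamma_j\|f\|_{\vB}^2+\eta\int m\big(\e^{2\Phi}|u|^2+\tfrac12\vL\big)\d x .
\end{align*}
Testing the equation with $m\bar u$ gives
\[
\eta\int m\,\e^{2\Phi}|u|^2\d x=\int m'\Im(\bar uu_t)\,\d x,\qquad
\int m\vL\,\d x=-\int m'\Re(\bar uu_t)\,\d x .
\]
Moreover
$2W_{tt}-2\Im(\bar uu_t)=\e^{-\Phi}(|u_t-\i\e^\Phi u|^2-|u_\theta|^2)$.
Altogether
\begin{equation}\label{eq:rad}
\int m'\e^{-\Phi}|u_t-\i\e^\Phi u|^2\d x\le C\gamma_j\|f\|_{\vB}^2
+\int m'\big(\e^{-\Phi}|u_\theta|^2-\eta\Re(\bar uu_t)\big)\d x .
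\end{equation}

Now let $u$ be a weak-star limit of $R(z_n)f$, where $z_n\to\lambda$ and
$\Im z_n>0$. By elliptic regularity the convergence holds in
$C^\infty_{\rm loc}$, so $u$ satisfies \eqref{eq:rad} with $\eta=0$. By
\eqref{eq:tail} and Fatou's lemma, $\e^{-\Phi}|u_\theta|^2$ is integrable
on each end. Hence the left side of \eqref{eq:rad} tends to zero as
$j\to\infty$. The Cauchy--Schwarz inequality and \eqref{eq:s1} then give
\eqref{eq:somm2}. By Step I all limit points coincide, and so the limit
exists.

\step{III} By \eqref{eq:besov} and density the limit exists for all
$f\in\vB$, and it solves the equation. By Caccioppoli's inequality the
operator $(\mathbf n-\i\sqrt\lambda)R(\lambda+\i0)$ is bounded from $\vB$
to $\vB^*$. It maps $C_c^\infty(M)$ into the closed subspace $\vB_0^*$,
and therefore it maps $\vB$ into $\vB_0^*$.
\end{proof}

\begin{remark}
Nothing is asserted here about surfaces all of whose ends have angle
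zero, nor about uniformity of \eqref{eq:besov} as $\Re z\to0$. In
particular, for planes with $K\ge0$ our results answer Yau's question
when $\int K\,\d A<2\pi$, but they do not cover the case
$\int K\,\d A=2\pi$.
\end{remark}

\end{document}
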